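\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[a4paper,hcentering,vcentering]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dive}{div}

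\title{Chaos in Rayleigh--B\'enard convection\\
at every large Rayleigh number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\emph{Abstract. } Consider a layer of Boussinesq fluid, uniformly heated
from below, between two rigid or two stress-free plates. The Prandtl
number and the two horizontal periods are given, and no condition is
imposed on them. We prove that for every sufficiently large Rayleigh
number $\Ra$ the full equations have a topological horseshoe, along which
a family of rolls reverses its circulation in a random way. The
topological entropy is at least $c\,\Ra^{1/4}$. For stress-free plates
it is at least $c\,\Ra^{1/2}$, and this already holds in the
two-dimensional model that Lorenz truncated. The proof finds, at each
large $\Ra$, three resonant modes whose slow dynamics is close to an
integrable system with explicit separatrices, and shows that these
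separatrices split.

\section{Introduction}

Thermal convection is the standard example of the idea that irregular
fluid motion is deterministic chaos~\cite{Lorenz,RT}. Lorenz kept three
Fourier modes of the two-dimensional model of Rayleigh and
Saltzman~\cite{Rayleigh,Saltzman}, and his system is now known to be
chaotic~\cite{MM,Tucker}. This does not carry over to the Boussinesq
equations. Indeed, Curry, Herring, Loncaric and Orszag~\cite{CHLO} found
numerically that the chaos of low order two-dimensional truncations
disappears when more modes are kept. Still, experiments and well resolved
computations~\cite{GB,EMPE} suggest that a given fluid in a given cell
has chaotic motions as soon as it is heated strongly enough.

The mathematical results that we know of require a tuning of the system.
The closest one is due to Vakulenko~\cite{Vakulenko}, who realizes
structurally stable flows in the Boussinesq equations by designing a heat
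source and other coefficients. When salinity, rotation or a magnetic
field is added, chaotic amplitude equations are asymptotically exact near
degenerate bifurcation points~\cite{PW,Rucklidge}. In pure convection,
heteroclinic networks appear near onset in cells of a special
size~\cite{PA}. For other dissipative equations, see the
computer-assisted proof~\cite{WZ} for the Kuramoto--Sivashinsky equation
at one value of its parameter, and the recent preprint~\cite{NS} on the
Navier--Stokes equations. Our purpose is to treat the classical
convection problem with no tuning: the fluid and the cell are prescribed,
and $\Ra$ is any large number.

We borrow the strategy of F\'ejoz and Guardia~\cite{FG}, who found a
horseshoe in the secular three-body problem without assuming that any
mass is small. They create a small parameter by going to a part of phase
space where scales separate. The slow system there is integrable at first
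order, its separatrix can be written down, and the next terms split it.
Here the Prandtl number and the cell play the role of the masses, and the
scales that separate are the size of the rolls and the depth of the
layer.

\section{The secular system in the deep layer regime}
\label{sec:secular}

Write $X=(x,z)\in\RR^2\times[-\frac12,\frac12]$. The velocity $u$ and the
deviation $\theta$ of the temperature from the linear profile satisfy
\begin{equation}\label{eq:RB}
\begin{cases}
\sigma^{-1}(\pa_tu+u\cdot\nabla u)+\nabla\varpi
   =\Delta u+\Ra\,\theta\,\mathbf e_z,\qquad \dive u=0,\\
\pa_t\theta+u\cdot\nabla\theta=\Delta\theta+u_3,
\end{cases}
\end{equation}
where $\sigma>0$ is the Prandtl number. On both plates $\theta=0$, and
either $u=0$ (\emph{rigid} plates) or $u_3=\pa_zu_1=\pa_zu_2=0$
(\emph{free} plates). In the \emph{spatial problem} the fields are
periodic in $x$ with respect to a lattice $\LL\subset\RR^2$. In the
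\emph{planar problem} $u_2=0$, nothing depends on $x_2$, and the fields
have a period $\ell$ in $x_1$.

Let $\Omega$ be the space of sequences of signs $(s_i)_{i\ge0}$ in which
no three consecutive terms are equal. The shift on $\Omega$ has dense
periodic points and entropy $\log\frac{1+\sqrt5}2$. By a
\emph{horseshoe} we mean a compact set $\Sigma$ of smooth fields with the
following properties.
\begin{itemize}
\item The solutions through $\Sigma$ are smooth and bounded for all
$t\in\RR$. They have a continuous positive time of first return to
$\Sigma$, and the return map $\PP:\Sigma\to\Sigma$ is continuous and
onto.
\item A continuous surjection $\Sigma\to\Omega$ semiconjugates $\PP$ to
the shift, and every periodic sequence is the image of a periodic point.
\end{itemize}
Its \emph{entropy} is the topological entropy of the semiflow on the
union of the orbits through $\Sigma$.

We prove that the spatial problem has a horseshoe for all $\sigma$, all
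$\LL$ and all large $\Ra$, with either kind of plates
(Theorem~\ref{thm:spatial}). The same holds for the planar problem with
free plates (Theorem~\ref{thm:planar}). We first compute the system that
governs three nearly neutral modes (Lemma~\ref{lm:secular}), and find a
robust horseshoe near the separatrices of its first order
(Proposition~\ref{prop:return}). Then we eliminate the other modes,
uniformly in $\Ra$ (Proposition~\ref{prop:reduction}). An
equidistribution argument shows that three suitable modes exist in the
given cell.

Put $K=\Ra^{1/4}$, and take $KX$, $K^2t$, $u/K$ and $K\theta$ as new
variables. Then~\eqref{eq:RB} becomes the same system with $\Ra=1$, in
the deep layer $|z|\le K/2$. We use these variables everywhere except in
the statements of the two theorems.

Given a discrete group $\Lambda\subset\RR^2$ of horizontal wave vectors,
let $H$ be the space of square integrable fields $U=(u,\theta)$ with
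horizontal spectrum in $\Lambda$, with $u$ solenoidal and tangent to the
plates, and such that
\[
u_1,u_2\text{ are odd in $x$ and even in $z$},\qquad
u_3,\theta\text{ are even in $x$ and odd in $z$}.
\]
In the planar problem we also impose $u_2=0$. The equations preserve
these symmetries. We use the products
\[
[U,U']=\sigma^{-1}u\cdot u'+\theta\theta',\qquad
\langle U,U'\rangle=\mean\,[U,U'],
\]
where the mean is taken over a period cell. All Sobolev norms are
likewise defined with means. The system reads
\begin{equation}\label{eq:abstract}
\dot U=LU+B(U,U),\qquad B(U,U')=-\Pi(u\cdot\nabla U'),
\end{equation}
where $\Pi$ is the orthogonal projection on $H$. The operator $L$ is
self-adjoint, has compact resolvent, and
\begin{equation}\label{eq:form}
\langle LU,U\rangle=\mean\left(2u_3\theta-|\nabla u|^2-|\nabla\theta|^2\right).
\end{equation}
It preserves the subspace $H_k$ of fields with horizontal wave vectors
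$\pm k$. By~\eqref{eq:form},
\begin{equation}\label{eq:short}
\langle LU,U\rangle\le-(|k|^2-1)\mean(|u|^2+\theta^2)
\qquad\text{on }H_k.
\end{equation}

\subsection{Nearly neutral modes}

For $0<k\le1$ let
\[
\nu(k)=\sqrt{k^{2/3}-k^2}.
\]
Its derivative is positive for $k<3^{-3/4}\approx0.44$ and negative for
$3^{-3/4}<k<1$. For $\xi=(k,\nu)\in\RR^2\times\RR$ we write
\[
\tilde\xi=(k,-\nu),\qquad e(\xi)=\left(-\frac{\nu k}{|k|^2},1\right),\qquad
P(\xi,\la)=\left(e(\xi),\frac1{|\xi|^2+\la}\right).
\]
Note that $e(\xi)\cdot\xi=0$. The next lemma is the large $K$ form of a
classical computation~\cite{PS}.

\begin{lemma}\label{lm:modes}
Fix $k^*\in(0,1)$. There are $c_0>0$ and real analytic functions
$\nu(k,\la)>0$ and $\phi(k,\la)$, defined near the square
$|k-k^*|,|\la|\le c_0$, with $\nu(k,0)=\nu(k)$ and $\pa_\la\nu<0$, such
that the following holds for $K$ large and $\big||k|-k^*\big|\le c_0$.
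A number $\la\in[-c_0,c_0]$ is an eigenvalue of $L$ on $H_k$ if and only
if
\begin{equation}\label{eq:quant}
\tfrac K2\,\nu(|k|,\la)-\phi_K(|k|,\la)\in\pi\ZZ,
\end{equation}
where $\phi_K=\phi+O(e^{-cK})$ in the $C^1$ norm. Such an eigenvalue is
simple. With $\xi=(k,\pm\nu(|k|,\la))$, an eigenfield is
\begin{equation}\label{eq:eigen}
P(\xi,\la)\sin(\xi\cdot X)-P(\tilde\xi,\la)\sin(\tilde\xi\cdot X)
+O\big(e^{-c(K/2-|z|)}\big),
\end{equation}
and the gradient of the remainder obeys the same bound.
\end{lemma}

\begin{proof}
A field of $H_k$ has the form
\[
(u_3,\theta)=(W,\Theta)\cos(k\cdot x),\qquad
(u_1,u_2)=\left(-\frac{W'k}{|k|^2}+Zk^\perp\right)\sin(k\cdot x),
\]
where $W,\Theta,Z$ are functions of $z$, the first two being odd. The
component $Z$ decouples and has eigenvalues at most $-\sigma|k|^2$, so it
plays no role if $c_0$ is small. With $D=\pa_z^2-|k|^2$, the remaining
equations are
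\[
(D-\la/\sigma)DW=|k|^2\Theta,\qquad (D-\la)\Theta=-W.
\]
They have the solutions $DW=-\kappa W$, $\Theta=W/(\kappa+\la)$, where
\[
\kappa(\kappa+\la/\sigma)(\kappa+\la)=|k|^2 .
\]
For small $\la$ this cubic has a real root $\kappa_0$ close to
$|k|^{2/3}$, with $\pa_\la\kappa_0<0$, and two non-real roots
$\kappa_\pm$. Let $\nu=(\kappa_0-|k|^2)^{1/2}$ and
$m_\pm=(|k|^2-\kappa_\pm)^{1/2}$, with positive real parts. The odd
solutions are
\[
W=b\sin\nu z+\sum_\pm b_\pm\frac{\sinh m_\pm z}{\sinh(m_\pm K/2)}.
\]
Set $b_0=b\sin(\nu K/2)$. The conditions $W=\Theta=0$ at $z=K/2$ read
$\sum b_l=\sum b_l/(\kappa_l+\la)=0$, the sums being over $l=0,+,-$. They
give $b_\pm=\gamma_\pm b_0$, where $\gamma_\pm$ are conjugate analytic
functions of $(|k|,\la)$. Thus $b\ne0$ for an eigenfield, which proves
simplicity and~\eqref{eq:eigen}.

For rigid plates the last condition is $W'=0$, that is,
\[
\cot\frac{\nu K}2=-\frac1\nu\sum_\pm\gamma_\pm m_\pm\coth\frac{m_\pm K}2 .
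\]
The right side is real and converges exponentially, with its derivatives,
as $K\to\infty$. Its arccotangent is $\phi_K$. For free plates, $W''=0$
gives $\sum b_l(\kappa_l+\la)=0$. The three conditions then form a
Vandermonde system, so they amount to $b_0=b_\pm=0$, and $\phi_K=0$.
\end{proof}

\subsection{Resonant triads and their secular system}

A \emph{triad} consists of three vectors $\xi_j^*=(k_j^*,\nu_j^*)$ such
that
\[
\xi_1^*+\xi_2^*+\xi_3^*=0,\qquad 0<|k_j^*|<1,\qquad
|\nu_j^*|=\nu(|k_j^*|).
\]
With $e_j=e(\xi_j^*)$, $P_j=P(\xi_j^*,0)$ and $\{i,j,l\}=\{1,2,3\}$, its
\emph{coefficients} are
\begin{equation}\label{eq:c}
c_l=(e_i\cdot\xi_j^*)\,[P_j,P_l]+(e_j\cdot\xi_i^*)\,[P_i,P_l].
\end{equation}
Since $e_i\cdot\xi_j^*=-e_i\cdot\xi_l^*$, we have $c_1+c_2+c_3=0$.

\begin{lemma}\label{lm:triads}
The following triads exist.
\begin{enumerate}
\item For each $b\in(0.5,0.9)$, a \emph{spatial triad}, depending
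continuously on $b$, with $|k_3^*|=b$, $|k_1^*|=|k_2^*|\in(0.9,1)$ and
$\nu_1^*=\nu_2^*>0$.
\item A \emph{planar triad}, with $(k_1^*,k_2^*,k_3^*)=(k^*,2k^*,-3k^*)$
along the $x_1$ axis, $k^*\in(\frac14,\frac13)$ and
$\nu_2^*,\nu_3^*<0<\nu_1^*$. The ratio $\nu_2^*/\nu_3^*$ is irrational.
\end{enumerate}
In both cases $c_1c_2c_3\neq0$ for every $\sigma>0$. Moreover, the group
generated by the $k_j^*$ is discrete, and meets the closed unit disc only
at $0$ and at the points $\pm k_j^*$.
\end{lemma}

\begin{proof}
1. We have $\max\nu^2<0.4$ and $\nu(0.9)^2>0.12$. Hence there is a unique
$k\in(0.9,1)$ with $2\nu(k)=\nu(b)$. With $h^2=k^2-b^2/4$, take
\[
\xi^*_{1,2}=(-b/2,\pm h,\nu(k)),\qquad \xi^*_3=(b,0,-2\nu(k)).
\]
The other nonzero vectors of the group have squared length at least
$\min(4b^2,k^2+2b^2,4h^2)>1$. One computes
\[
e_1\cdot\xi_2^*=e_2\cdot\xi_1^*
 =\nu(k)\left(1-\frac{k_1^*\cdot k_2^*}{k^2}\right)>0,\qquad
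e_1\cdot e_3=e_2\cdot e_3=1+\frac{\nu(k)^2}{k^2}>0 .
\]
So $c_3>0$. By symmetry $c_1=c_2$, and both equal $-c_3/2$.

2. On $[\frac14,\frac13)$ the function $\nu(k)-\nu(2k)-\nu(3k)$ has a
positive derivative. It is negative at $\frac14$, since
$\nu(\frac14)^2<0.34<\nu(\frac12)^2$. It is positive at $\frac13$, since
$\nu(\frac13)^2>0.36>\nu(\frac23)^2$ and $\nu(1)=0$. Let $k^*$ be its
zero, and note that $4k^*>1$.

Regard the $k_j^*$ as real numbers and let $n_j$ be their real cube
roots, so that $|\xi_j^*|^2=n_j^2$. The number
$d=k_1^*\nu_2^*-k_2^*\nu_1^*$ is negative and is invariant under cyclic
permutations. We have
\[
e_1\cdot\xi_2^*=\frac d{k_1^*},\qquad e_2\cdot\xi_1^*=-\frac d{k_2^*},\qquad
[P_i,P_j]=\frac{\sigma^{-1}\xi_i^*\cdot\xi_j^*+n_in_j}{k_i^*k_j^*}.
\]
As $(\xi_2^*-\xi_1^*)\cdot\xi_3^*=n_1^2-n_2^2$, this gives
\[
c_3=\frac{d}{\sigma k_1^*k_2^*k_3^*}\,(n_1-n_2)(n_1+n_2-\sigma n_3),
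\]
and cyclically. The $n_j$ are distinct. Since $n_1^3+n_2^3=-n_3^3$, the
numbers $n_1+n_2$ and $-n_3$ have the same sign. So $c_3\ne0$, and
likewise $c_1,c_2\neq0$.

Suppose that $\nu_2^*/\nu_3^*$ is rational. Then the vector with entries
$(\nu_m^*)^2=(mk^*)^{2/3}-(mk^*)^2$, $m=1,2,3$, is proportional to a
rational vector. Hence $(1,2^{2/3},3^{2/3})$ lies in the real span of two
rational vectors. This contradicts the linear independence of
$1,\sqrt[3]4,\sqrt[3]9$ over $\QQ$ \cite{Besicovitch}.
\end{proof}

Fix one of these triads. From now on $c$ and $C$ denote positive
constants that depend only on the triad and on $\sigma$. One of the
coefficients $c_j$ has the sign opposite to that of the other two. We set
$\mu_j=\al$ for this index, and $\mu_j=-1+\al$, $-1-\al$ for the two
others. The number $\al\in(0,1)$ will be fixed in
Section~\ref{sec:splitting}. Let $\phi_j=\phi(|k_j^*|,0)$.

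Let $\de\in(0,1]$ and let $\zeta>0$ be small. We say that
$(k_1,k_2,k_3,K)$ is \emph{$(\de,\zeta)$-tuned} if
\begin{itemize}
\item $K>1/\zeta$, $k_1+k_2+k_3=0$, and $|k_j-k_j^*|<\zeta$ up to a
common rotation; for the planar triad we require the form $(k,2k,-3k)$;
\item the numbers $\nu_j=\sign(\nu_j^*)\,\nu(|k_j|,\de\mu_j/K)$ satisfy
\begin{equation}\label{eq:tuned}
\dist\left(\tfrac K2|\nu_j|-\phi_j,\ \pi\ZZ\right)<\zeta,\qquad
K|\nu_1+\nu_2+\nu_3|<4 .
\end{equation}
\end{itemize}
We then take for $\Lambda$ the group generated by the $k_j$.

\begin{lemma}\label{lm:secular}
For tuned data, $L$ has on $H_{k_j}$ an eigenvalue
$\la_j=(\de\mu_j+O(\zeta))/K$, with a unit eigenfield $E_j$. There is a
number $S\in[c,C]$ such that, for $U=\sum a_jE_j$ and
$\{i,j,l\}=\{1,2,3\}$,
\[
\langle B(U,U),E_l\rangle=Sc_l\,a_ia_j+O(\zeta|a|^2).
\]
The implied constants do not depend on $\de$.
\end{lemma}

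\begin{proof}
At $\la=\de\mu_j/K$, the left side of~\eqref{eq:quant} is
$O(\zeta)$-close to $\pi\ZZ$. Its derivative in $\la$ lies in
$[-CK,-cK]$. This gives $\la_j$. The signed vertical wave number of $E_j$
is $\nu_j+O(\zeta/K)$. So the wave vectors $\xi_j$ of the $E_j$ have sum
$(0,\chi/K)$, with $|\chi|\le5$. The field~\eqref{eq:eigen} has norm
$[P_j,P_j]^{1/2}+O(\zeta)$.

Insert~\eqref{eq:eigen} in $\langle B(E_i,E_j),E_l\rangle$. The boundary
layers contribute $O(1/K)$. A product of three plane waves has zero mean
unless the total horizontal wave vector vanishes. Its mean is $O(1/K)$ if
the total vertical wave number stays away from zero.

If an index is repeated, a larger contribution would require that the
horizontal and vertical wave numbers of one member of the triad be twice
those of another. This is impossible, since all three satisfy
$|\xi|^6=|k|^2$. If the indices are distinct, only the sums
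$\pm\sum\xi_j$ and $\pm\sum\tilde\xi_j$ count, and by the symmetry in $z$
they contribute equally. Now
\[
\mean\big(\sin(\xi_i\cdot X)\cos(\xi_j\cdot X)\sin(\xi_l\cdot X)\big)
=-\frac14\,\frac{\sin(\chi/2)}{\chi/2}.
\]
Therefore
$\langle B(E_i,E_j),E_l\rangle=S\,(e_i\cdot\xi_j^*)[P_j,P_l]+O(\zeta)$,
where
\[
S=\frac{\sin(\chi/2)}{\chi}\prod_j[P_j,P_j]^{-1/2}.
\]
This is bounded below because $|\chi|\le5<2\pi$.
\end{proof}

Set $\eps=\de/K$ and write
\begin{equation}\label{eq:ansatz}
U(t)=\frac\eps S\sum_ja_j(\eps t)E_j+V(t),\qquad V(t)\perp E_1,E_2,E_3 .
\end{equation}
If $V$ and the errors of Lemma~\ref{lm:secular} are dropped, we get
$\dot a_l=\mu_la_l+c_la_ia_j$ in the slow time $\eps t$. To normalize
this system, suppose that $\mu=(-1+\al,-1-\al,\al)$ and $c_1,c_2>0>c_3$.
The other cases reduce to this one by a permutation and by $a\mapsto-a$.
Define $A=(y,p,q)$ by
\[
y=\sqrt{c_1c_2}\,a_3,\qquad p+q=\sqrt{c_2|c_3|}\,a_1,\qquad
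p-q=\sqrt{c_1|c_3|}\,a_2 .
\]
We obtain the \emph{secular system} $\dot A=F(A)$:
\begin{equation}\label{eq:sec}
\begin{cases}
\dot y=\al y-p^2+q^2,\\
\dot p=(y-1)p+\al q,\\
\dot q=-(y+1)q+\al p .
\end{cases}
\end{equation}
It does not depend on $\sigma$. Three-wave systems with growth and
damping have long been observed to be chaotic~\cite{VR,Kras}. The idea of
describing them by a one-dimensional map when the growth is slow is taken
from Hughes and Proctor~\cite{HP}. We need a statement that survives a
small forcing, and we prove it in the next two sections.

\section{The first order phase portrait}
\label{sec:portrait}

System~\eqref{eq:sec} is symmetric under $(y,p,q)\mapsto(-y,q,p)$. With
$r=(p^2+q^2)^{1/2}$ and $v=q/p$, it gives
\begin{equation}\label{eq:rv}
\frac{\dot r}r=-1+\frac{y(p^2-q^2)+2\al pq}{r^2},\qquad
\dot v=-2yv+\al(1-v^2).
\end{equation}

When $\al=0$, the $y$ axis consists of equilibria, which are unstable for
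$|y|>1$. The quantity $e^{2t}pq$ is constant, and the planes $q=0$ and
$p=0$ are invariant. In the first plane $(y-1)^2+p^2$ is a first
integral. For $Y>1$ and $\beta=Y-1$, the separatrix
\begin{equation}\label{eq:separatrix}
y(t)=1-\beta\tanh\beta t,\qquad p(t)=\frac\beta{\cosh\beta t},\qquad q(t)=0
\end{equation}
goes from $y=Y$ to $y=2-Y$. We call such an excursion a \emph{burst}. The
variable $y$ is the amplitude of a family of rolls, and a burst reverses
these rolls exactly when $Y>2$.

Let $I_0=[1.5,1.9]$ and $I_1=[2.1,2.7]$. On a thin cylinder $r=\rho$,
consider the rectangles
\[
R_j^+=\left\{r=\rho,\ p>0,\ y\in I_j,\
\tfrac\al{10}\le v\le\tfrac1{10}\right\},\qquad j=0,1,
\]
and their images $R_j^-$ under the symmetry. In what follows $\rho$ is
chosen small first, and then $\al$ is chosen small in terms of $\rho$.

\begin{lemma}\label{lm:burst}
An orbit that starts in $R_0^+\cup R_1^+$ with $y=Y$ leaves the tube
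$r\le\rho$ transversally. It stays in $\{|y|<3,\ r<2\}$ until it first
meets the cylinder again. It then enters the tube transversally, with
$y=2-Y+O(\rho)$, after a time bounded independently of $\al$.
\end{lemma}

\begin{proof}
By compactness and transversality, it is enough to treat $\al=0$ and
$0\le v(0)\le\frac1{10}$. As long as $|y-1|\le1.8$, we have
$0\le q\le\frac\rho{10}e^{-t/5}$. The derivative of $(y-1)^2+p^2$ is
$2(y-1)q^2$, so
\[
(y-1)^2+p^2=(Y-1)^2+O(\rho^2).
\]
Since $Y-1\le1.7$, these estimates hold for all $t\ge0$.

Hence, whenever $r=\rho$, the variable $y$ is $O(\rho^2)$-close to $Y$ or
to $2-Y$, and $(p^2-q^2)/r^2\in[0.98,1]$. By~\eqref{eq:rv}, $\dot r>0$ in
the first case and $\dot r<0$ in the second. While $r\ge\rho$ we have
$\dot y\le-\rho^2/2$. So the orbit comes back to the cylinder in bounded
time. At that moment $\dot r\le0$, and we are in the second case.
\end{proof}

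\section{Splitting of separatrices and horseshoes}
\label{sec:splitting}

For $2<Y<3$, the separatrix~\eqref{eq:separatrix} arrives along the
strong stable direction of its endpoint. If it remained in the plane
$q=0$ for $\al>0$, the orbit would then drift to $y=-\infty$ without any
further burst. But
$\frac d{dt}(e^{2t}pq)=\al e^{2t}(p^2+q^2)$, and the corresponding
Melnikov integral is
\[
\int_\RR\frac{\beta^2e^{2t}}{\cosh^2\beta t}\,dt
=\frac{2\pi}{\sin(\pi/\beta)}\ne0,\qquad \beta>1,
\]
as one sees from the residue at $t=i\pi/(2\beta)$. So the splitting is of
order $\al$. Because the integrand has a sign, the splitting has a global
form, which is the one we use.

\begin{lemma}\label{lm:cone}
An orbit that starts in the cone $\{p>0,\ \al/10\le v\le10/\al\}$ lies in
its interior at later times, as long as $|y|\le4$.
\end{lemma}

\begin{proof}
The $y$ axis is invariant, so the orbit does not meet it. At $v=\al/10$,
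\eqref{eq:rv} gives $\dot v\ge\al(1-0.8-\al^2/100)>0$. The other side of
the cone is symmetric.
\end{proof}

Between two bursts the orbit drifts along the $y$ axis. It leaves the
axis according to an entry--exit relation of a familiar kind
(see~\cite{DS}). Let $g(y)=y-\log y$. For $0<y<1$ define $\Phi(y)>1$ by
$g(\Phi(y))=g(y)$. The function $\Phi$ is decreasing, and evaluating $g$
shows that
\begin{equation}\label{eq:values}
3<\Phi(0.1)<3.8,\qquad\Phi(0.5)<1.8,\qquad1.3<\Phi(0.7)<1.4 .
\end{equation}

\begin{lemma}\label{lm:slow}
Consider an orbit that starts in the cone, with $r=\rho$ and with $y=y_0$
at distance $O(\rho)$ from $[0.1,0.7]$. It stays in
$\{r<\rho,\ 0<y<4\}$ for a time $O(1/\al)$. It then crosses the cylinder
transversally, with $y=\Phi(y_0)+O(\rho)$ and $\al/10<v\le2\al$.
\end{lemma}

\begin{proof}
Let $\bar y=y_0e^{\al t}$. Let $[0,t_1]$ be the maximal interval on which
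\[
r\le\rho,\qquad \bar y\le3.9,\qquad J(t):=\int_0^tr^2\le\rho .
\]
On this interval $\al t$ is bounded and $|y-\bar y|\le e^{\al t}J=O(\rho)$.
So $0<y<4$, and Lemma~\ref{lm:cone} applies. From above we have
$\dot r/r\le y-1+\al$. From below we have $r\ge p$, $\dot p\ge(y-1)p$
and, thanks to the cone, $p(0)\ge\al\rho/11$. We integrate, and take
$\al$ so small that $\al|\log\al|\le\rho$. This gives
\begin{equation}\label{eq:entryexit}
\al\log(r/\rho)=g(\bar y)-g(y_0)+O(\rho).
\end{equation}
We distinguish three stages.
\begin{itemize}
\item While $\bar y\le0.8$, we have $\dot r/r\le-1/10$. This stage
contributes at most $5\rho^2$ to $J$.
\item While $0.8\le\bar y\le1.2$, we have
$g(\bar y)\le g(0.8)<g(0.7)-0.03$. By~\eqref{eq:entryexit},
$r\le\rho e^{-1/(100\al)}$. This stage lasts $\al^{-1}\log\frac32$, and
contributes at most $\rho^2$ to $J$. From its beginning on,
$\dot v\le-v+\al$. Since $v\le10/\al$ initially, we get $v\le2\al$ at its
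end and afterwards.
\item While $\bar y\ge1.2$, it follows from~\eqref{eq:rv} that
$\dot r/r\ge1/10$. This stage contributes at most $5\rho^2$ to $J$.
\end{itemize}
Thus $J(t_1)\le11\rho^2<\rho$. Also $\bar y(t_1)<3.9$,
by~\eqref{eq:entryexit} and~\eqref{eq:values}. So $r(t_1)=\rho$, and
$t_1$ belongs to the third stage. The value of $y(t_1)$ is read
from~\eqref{eq:entryexit}.
\end{proof}

On the part of the cylinder where $p,q>0$, use the coordinates
$(Y,v)=(y,q/p)$ if $y>0$, and $(Y,v)=(-y,p/q)$ if $y<0$. Define
\[
f(Y)=\Phi(|2-Y|).
\]

\begin{proposition}\label{prop:return}
There are positive numbers $\rho,\al,\eta,d,T$ with the following
property. Let $h\in L^\infty([0,T],\RR^3)$ with $|h|\le\eta$, and let $A$
solve $\dot A=F(A)+h$ with $A(0)\in R_j^s$ of coordinates $(Y,v)$.
\begin{enumerate}
\item The next outward crossing of the cylinder occurs at a time
$\tau\in[d,T]$. On $[0,\tau]$ we have $|A|\le5$, and $|\dot r|\ge d$ with
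a locally constant sign wherever $|r-\rho|\le d$.
\item The sign of $y(\tau)$ is $s$ if $j=0$, and $-s$ if $j=1$.
\item The coordinates $(\hat Y,\hat v)$ of $A(\tau)$ satisfy
$|\hat Y-f(Y)|<\frac1{10}$ and $\frac\al{10}<\hat v<\frac1{10}$.
\item The time $\tau$ and the solution depend continuously on $A(0)$ and
on $h$, for the weak-$*$ topology on $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $h=0$, items 1--3 follow from Lemmas~\ref{lm:burst}, \ref{lm:cone}
and~\ref{lm:slow}, the last one being used through the symmetry when
$j=1$. This fixes $\rho$ and $\al$. The resulting arcs form a compact
family and cross the cylinder transversally. By Gronwall's inequality,
items 1--3 persist for small $\eta$, with a smaller $d$ and a larger $T$.

If the data converge, the solutions are equi-Lipschitz, and each of their
limits solves the limiting integral equation. So they converge uniformly.
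The crossing times converge by transversality.
\end{proof}

These five numbers are now fixed. By item 3 and~\eqref{eq:values},
\begin{equation}\label{eq:cover}
\hat Y<1.9\ \text{ if }Y=1.5,\qquad
\hat Y>2.9\ \text{ if }Y\in\{1.9,\,2.1\},\qquad
\hat Y<1.5\ \text{ if }Y=2.7 .
\end{equation}
Thus the return map stretches $I_0$ over $I_1$, and $I_1$ over both $I_0$
and $I_1$. These are covering relations in the sense of~\cite{ZG}.

\subsection{Horseshoes for the Boussinesq equations}

The modes collected in $V$ include many unstable ones, and also some that
relax more slowly than the secular system evolves. For this reason we do
not look for an invariant manifold. We solve for $V$ as a functional of
the whole trajectory $A$.

\begin{proposition}\label{prop:reduction}
There are $\de,\zeta>0$ such that the following holds for all
$(\de,\zeta)$-tuned data. To each measurable $A:\RR\to\{|A|\le5\}$ one
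can associate functions $V[A]$ and $\Rem[A]$, with $|\Rem[A]|\le\eta$, in
such a way that:
\begin{enumerate}
\item the construction commutes with time translations;
\item if $A_n\to A$ almost everywhere, then $\Rem[A_n]\to\Rem[A]$ almost
everywhere;
\item if $A$ is Lipschitz and $\dot A=F(A)+\Rem[A]$,
then~\eqref{eq:ansatz} with $V=V[A]$ is a smooth solution
of~\eqref{eq:abstract}. For given data, these solutions form a bounded
set in every $C^n$ norm in space and time.
\end{enumerate}
\end{proposition}

We postpone the proof to Section~\ref{sec:proof}. The important point is
that $\de$ and $\zeta$ do not depend on $K$. From now on \emph{tuned}
refers to these two values.

\begin{corollary}\label{cor:horseshoe}
For tuned data, \eqref{eq:abstract} has a horseshoe of entropy at least
$\frac{\de}{KT}\log\frac{1+\sqrt5}2$.
\end{corollary}

\begin{proof}
Let $(s_i)$ be a sequence of $\Omega$ of period $n$, and extend it to
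$i\in\ZZ$. Set $j_i=0$ if $s_{i+1}=s_i$, and $j_i=1$ otherwise. Then
$j_i=0$ implies $j_{i+1}=1$.

Let $\mathcal K$ be the set of $n$-periodic sequences $(Y_i,v_i,h_i)$
with $Y_i\in I_{j_i}$, $v_i\in[\frac\al{10},\frac1{10}]$, and $h_i$ in
the closed ball of radius $\eta$ of $L^\infty([0,T],\RR^3)$. With the
weak-$*$ topology, $\mathcal K$ is convex, compact and metrizable. Apply
Proposition~\ref{prop:return} to the point $(Y_i,v_i)$ of
$R_{j_i}^{s_i}$ and to the forcing $h_i$. We get an arc of duration
$\tau_i$, which ends at a point of sign $s_{i+1}$ and coordinates
$(\hat Y_i,\hat v_i)$. Place these arcs on the intervals $[t_i,t_{i+1})$,
where $t_0=0$ and $t_{i+1}=t_i+\tau_i$. This defines a periodic,
piecewise continuous function $A$.

Define a map of $\mathcal K$ to itself by
\[
Y_i\mapsto\mathrm{pr}_i\big(Y_i-(-1)^{j_i}(\hat Y_i-Y_{i+1})\big),\qquad
v_i\mapsto\hat v_{i-1},\qquad
h_i\mapsto\Rem[A](t_i+\cdot\,),
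\]
where $\mathrm{pr}_i$ sends a number to the nearest point of $I_{j_i}$.
If a sequence converges in $\mathcal K$, then the $t_i$ converge and the
functions $A$ converge almost everywhere. Hence the $\Rem[A]$ converge in
$L^1_{\rm loc}$, and the map is continuous. By the Schauder--Tychonoff
theorem it has a fixed point.

By~\eqref{eq:cover}, the map pushes $Y_i$ strictly inwards when $Y_i$ is
an endpoint of $I_{j_i}$. So at the fixed point every $Y_i$ is interior,
and $\hat Y_i=Y_{i+1}$. The arcs therefore match, and
$\dot A=F(A)+\Rem[A]$. Proposition~\ref{prop:reduction} gives a periodic
solution of~\eqref{eq:abstract} for which $y$ has the sign $s_i$ at the
$i$-th outward crossing of the cylinder.

Let $\Sigma$ be the closure of the set of values of all these solutions
at their outward crossings. By the $C^n$ bounds, $\Sigma$ is compact, and
each of its points lies on a bounded smooth solution defined on $\RR$.
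This solution satisfies $|\dot A-F(A)|\le\eta$ and starts in one of the
four rectangles. By Proposition~\ref{prop:return}, the time of the next
outward crossing is continuous on $\Sigma$. The resulting map $\PP$ is
continuous and permutes a dense subset, so $\PP(\Sigma)=\Sigma$. The
signs of $y$ along the orbits of $\PP$ define a continuous map to
$\Omega$. Its image is closed and contains the periodic sequences, so it
is $\Omega$.

Finally, suppose that the functions $A$ of two solutions issued from
$\Sigma$ stay within a small distance $d'$ of each other on
$[0,(n+1)T]$. By item 1 of Proposition~\ref{prop:return}, their first $n$
outward crossings pair off, at times that differ by $O(d')$. Since
$|y|\ge1.5$ at these crossings, the first $n$ signs agree when $d'$ is
small enough, independently of $n$. So distinct words of length $n$ give
uniformly separated orbits within the time $(n+1)T/\eps$. The bound on
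the entropy follows.
\end{proof}

It remains to find tuned data inside a given cell. In the next two
statements, entropy refers to the time variable of~\eqref{eq:RB}, so it
is $K^2$ times the entropy in the rescaled variables.

\begin{theorem}\label{thm:spatial}
Fix any Prandtl number $\sigma>0$ and any lattice of periods $\LL$, and
let the plates be rigid or free. There are $\Ra_0$ and $c>0$ such that,
for every $\Ra\ge\Ra_0$, the spatial problem~\eqref{eq:RB} has a
horseshoe of entropy at least $c\,\Ra^{1/4}$.
\end{theorem}

\begin{proof}
Let $\LL^*=\{k:k\cdot\LL\subset2\pi\ZZ\}$. By
Corollary~\ref{cor:horseshoe}, it suffices to find, for every large $K$,
tuned data with $Kk_1,Kk_2\in\LL^*$.

Identify $\RR^2$ with $\CC$. For the spatial triads, the ratio
$k_1^*/k_2^*$ is a continuous function of $b$. It is not constant,
because $b/|k_1^*|$ is not. As $\LL$ is countable, we can fix $b$ so that
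\begin{equation}\label{eq:irr}
\bar l_1k_1^*+\bar l_2k_2^*\ne0\qquad
\text{for all }(l_1,l_2)\in\LL^2\setminus\{0\}.
\end{equation}

We first disregard the lattice. The solutions $\nu$ of
$\frac K2\nu-\phi_j\in\pi\ZZ$ form a progression of step $2\pi/K$. In
these progressions choose $\nu_1$ and $\nu_2$ within $\pi/K$ of
$\nu_1^*$, and then $|\nu_3|$ within $\pi/K$ of $\nu_1+\nu_2$. Since
$|k_j^*|>3^{-3/4}$, we have $\pa_k\nu\ne0$ at $(|k_j^*|,0)$. So there are
lengths $r_j=|k_j^*|+O(1/K)$ with $\nu(r_j,\de\mu_j/K)=|\nu_j|$. The
triangle of the $k_j^*$ is nondegenerate. Hence there are vectors
$k_j^K\to k_j^*$ with zero sum and with lengths $r_j$.

For large $K$ these data are tuned, and the left sides
of~\eqref{eq:tuned} are $0$ and at most $\pi$. Hence there is
$\zeta'>0$, independent of $K$, such that the data remain tuned if we
rotate the $k_j^K$, move the first two by at most $\zeta'/K$, and adjust
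the third one to keep a zero sum.

Now consider the image of the uniform probability measure on the circle
under
\[
\vartheta\longmapsto Ke^{i\vartheta}(k_1^K,k_2^K)\in(\RR^2/\LL^*)^2 .
\]
Its Fourier coefficient of index $(l_1,l_2)\in\LL^2\setminus\{0\}$ is
$J_0(K|\bar l_1k_1^K+\bar l_2k_2^K|)$, where $J_0$ is the Bessel
function. By~\eqref{eq:irr}, this tends to $0$ as $K\to\infty$. So the
measure converges to the Haar measure (a standard argument,
cf.~\cite{Randol}). In particular, for every large $K$ there is an angle
$\vartheta$ such that both $Ke^{i\vartheta}k_1^K$ and
$Ke^{i\vartheta}k_2^K$ are within $\zeta'$ of $\LL^*$. We take the two
nearby lattice points as $Kk_1$ and $Kk_2$.
\end{proof}

\begin{theorem}\label{thm:planar}
Fix any Prandtl number $\sigma>0$, and consider the planar
problem~\eqref{eq:RB} with period $\ell$.
\begin{enumerate}
\item With free plates, for every $\ell$ there are $\Ra_0$ and $c>0$ such
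that for every $\Ra\ge\Ra_0$ there is a horseshoe of entropy at least
$c\,\Ra^{1/2}$.
\item With rigid plates, for every $\ell$ outside a countable set, there
is a horseshoe of entropy at least $c\,\Ra^{1/4}$ for a set of values of
$\Ra^{1/4}$ of positive lower density.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove item 2, for both kinds of plates. Take the planar triad,
and set
\[
\Psi_m(k,K)=\tfrac K2\,\nu(mk,\de\mu_m/K)-\phi_m,\qquad m=1,2,3 .
\]
Choose $\chi_0\in[-\pi,\pi]$ congruent to $2(\phi_1-\phi_2-\phi_3)$
modulo $2\pi$. Recall that $\nu(k)-\nu(2k)-\nu(3k)$ has a simple zero at
$k^*$. So the equation
\[
\nu(k,\de\mu_1/K)-\nu(2k,\de\mu_2/K)-\nu(3k,\de\mu_3/K)=\chi_0/K
\]
has a solution $k=k(K)$ which is analytic in $1/K$ and tends to $k^*$.
Along this solution, $\Psi_1-\Psi_2-\Psi_3\in\pi\ZZ$ and
\[
\left(\tfrac12\ell Kk,\ \Psi_2,\ \Psi_3\right)
=\tfrac K2\left(\ell k^*,|\nu_2^*|,|\nu_3^*|\right)+\mathrm{const}+O(1/K).
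\]
Since $\nu_2^*/\nu_3^*$ is irrational, the three frequencies are
rationally independent for all $\ell$ outside a countable set. By the
Kronecker--Weyl theorem, the left side then lies in any given
neighborhood of $\pi\ZZ^3$ for a set of $K$ of positive lower density.
For such $K$, we move $k$ by a small multiple of $1/K$ so that
$\ell Kk\in2\pi\ZZ$. If the neighborhood is small and $K$ is large, the
data $(k,2k,-3k,K)$ are tuned. They are compatible with the period
$\ell$, and Corollary~\ref{cor:horseshoe} gives item 2.

Now let the plates be free. We have just seen that some pair $(k_0,K_0)$
gives tuned data. Tuning is an open condition. So there is a horseshoe,
of entropy at least some $c'>0$, for all $(k,K')$ in a neighborhood of
$(k_0,K_0)$. Let $\ell$ be arbitrary. For every large $K$ there are
positive integers $M$ and $N$ such that $k=2\pi M/(\ell K)$ and $K'=K/N$
lie in this neighborhood.

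We use the well known fact that a solution between free plates extends
across them by reflection, with $u_1$ even and $u_3,\theta$ odd. Stacking
$N$ copies of the layer of depth $K'$, we get a horseshoe in the layer of
depth $K$, with horizontal period $\ell K$. Its entropy is unchanged. In
the time variable of~\eqref{eq:RB}, it is at least $c'K^2$.
\end{proof}

\begin{remark}
A planar solution whose wave vector belongs to $\LL^*$ is also a spatial
solution. So, for free plates, the bound in Theorem~\ref{thm:spatial}
improves to $c\,\Ra^{1/2}$. Also, our planar solutions are symmetric in
$x_1$. They therefore solve the problem in a rectangle of width $\ell/2$
with stress-free insulating side walls, which is the system that Lorenz
truncated.
\end{remark}

\begin{remark}
Our horseshoes consist of small scale flows near the unstable conducting
state. We do not claim that they attract, that they are uniformly
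hyperbolic, or that the exponents $1/4$ and $1/2$ are sharp. For the
planar problem between rigid plates we do not reach every large $\Ra$,
because neither rotations nor stacking are available there.
\end{remark}

\section{Proof of Proposition \ref{prop:reduction}}
\label{sec:proof}

Let $\XX$ be the space of continuous fields in the form domain of $L$,
with the norm
\[
\|U\|_\XX=\|U\|_{L^\infty}+\|\nabla U\| .
\]
Recall that $\|\cdot\|$ is a mean square norm. Clearly
\begin{equation}\label{eq:B}
\|B(U,U')\|\le C\|U\|_\XX\|U'\|_\XX .
\end{equation}
By~\eqref{eq:eigen}, the unit eigenfields given by Lemma~\ref{lm:modes}
are bounded in $\XX$, uniformly in $K$.

For small $\zeta$, the vectors of $\Lambda$ other than $0$ and $\pm k_j$
have length at least $1+c$. By~\eqref{eq:short}, we may decrease $c_0$ so
that $L<-c_0$ on the corresponding spaces $H_k$. The orthogonal
complement of $E_1,E_2,E_3$ is then the sum of three invariant subspaces.
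\begin{itemize}
\item $H_0$ consists of the fields that do not depend on $x$. By parity
and incompressibility, they have the form $(0,\theta(z))$.
\item $H_{\rm near}$ is spanned by the other eigenfields in the spaces
$H_{k_j}$ with $|\la|\le c_0$.
\item $H_{\rm far}$ is spanned by all the remaining eigenfields. They
have $|\la|>c_0$.
\end{itemize}
The left side of~\eqref{eq:quant} has derivative $O(K)$ in $\la$. So the
eigenvalues of $H_{k_j}$ in $[-c_0,c_0]$ are at least $c/K$ apart. Since
$|\la_j|\le C(\de+\zeta)/K$, for small $\de$ and $\zeta$ we can number
the eigenvalues of $H_{\rm near}$ so that
\begin{equation}\label{eq:gap}
|\la^{(n)}|\ge cn/K,\qquad n=1,2,\dots
\end{equation}

Let $G(t)$ be the Green function of $\pa_t-L$ on this complement. For
$t>0$ it is $e^{tL}$ times the projection on the negative spectrum. For
$t<0$ it is $-e^{tL}$ times the projection on the positive spectrum. We
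extend it by zero on the $E_j$.

\begin{lemma}\label{lm:green}
There is a function $g_K$ with $\int_\RR g_K\le CK$ such that
\[
\|G(t)B(U,U')\|_\XX\le g_K(t)\,\|U\|_\XX\|U'\|_\XX .
\]
\end{lemma}

Let us first deduce the proposition. Given $A$, let $U_A(t)$ be the first
term of~\eqref{eq:ansatz}, so that $\|U_A\|_\XX\le C\eps$. Consider the
equation
\begin{equation}\label{eq:V}
V(t)=\int_\RR G(t-t')\,B(U_A+V,U_A+V)(t')\,dt'
\end{equation}
in the ball of radius $\eps$ of $L^\infty(\RR,\XX)$. By
Lemma~\ref{lm:green}, the right side has norm at most
$CK\eps^2=C\de\eps$, and Lipschitz constant at most $C\de$. So for small
$\de$ there is a unique solution $V[A]$, and
$\|V[A]\|_\XX\le C\de\eps$. By uniqueness, it commutes with translations.

Suppose that $A_n\to A$ almost everywhere. By dominated convergence, each
Picard iterate of~\eqref{eq:V} converges in $\XX$ at every time. The
contraction is uniform, so $V[A_n](t)\to V[A](t)$ for every $t$.

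With $U=U_A+V[A]$, the component of~\eqref{eq:abstract} along $E_l$ is,
in the slow time,
\[
\dot a_l=\frac{\la_l}\eps a_l+\frac S{\eps^2}\langle B(U,U),E_l\rangle .
\]
By Lemma~\ref{lm:secular} and~\eqref{eq:B}, the right side equals
\[
\mu_la_l+c_la_ia_j+O(\zeta/\de)+O(\de).
\]
We define $\Rem[A]$ as the sum of the two error terms, written in the
coordinates $(y,p,q)$. Choosing first $\de$ and then $\zeta$, we get
$|\Rem[A]|\le\eta$. This proves items 1 and 2.

If $\dot A=F(A)+\Rem[A]$, then $U$ is a mild solution
of~\eqref{eq:abstract} on $\RR$, bounded in $H^1\cap L^\infty$. As
$B(U,U)\in L^\infty(\RR,H)$, it is a strong solution. Bounded strong
solutions are smooth, with bounds on all derivatives, by the usual
parabolic bootstrap~\cite{Temam}. This proves item 3.

\begin{proof}[Proof of Lemma \ref{lm:green}]
Assume that $\|U\|_\XX=\|U'\|_\XX=1$ and let $Q=B(U,U')$, so that
$\|Q\|\le C$. We estimate the three components of $G(t)Q$ separately.

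\emph{Far modes.} By~\eqref{eq:form}, there is a constant $C_1$ such that
$L_1=C_1-L\ge1$ and $\|V\|_{H^1}\le C\|L_1^{1/2}V\|$ for all $V$. The
local estimate for the Stokes system bounds the $H^2$ norm of the velocity
on a unit box by its $H^1$ norm and by the $L^2$ norm of the force on a
larger box. See~\cite[Ch.~IV]{Galdi} for interior boxes and for rigid
plates; free plates reduce to the interior case by reflection. We sum
this estimate, and its analogue for $\theta$, over the cell. Since the
horizontal section of the cell stays in a compact family, we get
$\|V\|_{H^2}\le C\|L_1V\|$ uniformly in $K$. Agmon's inequality on each
unit box gives
\[
\|V\|_{L^\infty}\le C\sqrt K\,\|V\|_{H^1}^{1/2}\|V\|_{H^2}^{1/2},
\]
where the factor $\sqrt K$ comes from our use of means. On $H_{\rm far}$
the spectral theorem gives
$\|L_1^sG(t)\|\le C(1+|t|^{-s})e^{-c|t|}$ for $s=\frac12,1$. So the far
component has $\XX$ norm at most
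\[
C\sqrt K\,(1+|t|^{-3/4})e^{-c|t|},
\]
whose integral is $O(\sqrt K)$.

\emph{Near modes.} The unit eigenfields are bounded in $\XX$.
By~\eqref{eq:gap} and the Cauchy--Schwarz inequality, the near component
has $\XX$ norm at most
\[
C\Big(\sum_{n\ge1}e^{-2cn|t|/K}\Big)^{1/2}\|Q\|
\le C\big(e^{2c|t|/K}-1\big)^{-1/2}.
\]
The integral of this function is $O(K)$.

\emph{Mean temperature.} Let $\omega_n=2\pi n/K$. The functions
$\sqrt2\sin\omega_nz$, $n\ge1$, form an orthonormal basis of $H_0$, with
eigenvalues $-\omega_n^2$. These can be as small as $K^{-2}$, but the
nonlinearity is a divergence. Indeed, the component of $Q$ in $H_0$ is
$(0,-\pa_zm)$, where $m(z)$ is the horizontal mean of $u_3\theta'$, and
$|m|\le1$. Its coefficients are $\omega_nm_n$, where the $m_n$ are the
cosine coefficients of $m$. We thus have both $\sum m_n^2\le1$ and
$\sum\omega_n^2m_n^2\le C$.

For $t>0$, the $L^\infty$ norm of this component of $G(t)Q$ is at most
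\[
C\Big(\sum_{n\ge1}\omega_n^2e^{-2\omega_n^2t}\Big)^{1/2}
\le\frac CK\Big(\frac t{K^2}\Big)^{-3/4}e^{-ct/K^2},
\]
whose integral is $O(K)$. The mean square norm of its gradient is
\[
\Big(\sum_{n\ge1}\omega_n^4m_n^2e^{-2\omega_n^2t}\Big)^{1/2}
\le C\min\big(t^{-1/2},\,t^{-1}\big)\,e^{-ct/K^2},
\]
whose integral is $O(\log K)$. We take for $g_K$ the sum of these four
bounds.
\end{proof}

\end{document}
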